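\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Irrp}{\mathrm{Irr}_{p'}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\sR}{{}^*\!R}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\wt}{\widetilde}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conjA}{Conjecture A}
\newtheorem*{conjB}{Conjecture B}
\numberwithin{equation}{section}

\begin{document}

\title{McKay bijections and character degrees in all finite groups}
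\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Giannelli's refinement of the McKay conjecture for all finite groups and all primes. We also prove its blockwise version for symmetric groups.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$, a finite group $G$ and a Sylow $p$-subgroup $P$ of $G$, and write $\Irrp(G)$ for the set of irreducible characters of $G$ of degree prime to $p$. The McKay conjecture is the equality
$$|\Irrp(G)|=|\Irrp(N_G(P))|.$$
It was reduced to simple groups by Isaacs, Malle and Navarro \cite{IMN}, and its proof was completed by Cabanes and Sp\"ath \cite{CS26}. Giannelli \cite{Gia} predicted that the two sets can be matched in a way that respects the sizes of the degrees.

\begin{conjA}
For every $G$, $p$ and $P$ as above, there is a bijection $\varepsilon:\Irrp(G)\to\Irrp(N_G(P))$ with $\varepsilon(\chi)(1)\leq\chi(1)$ for all $\chi\in\Irrp(G)$.
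\end{conjA}

The main theorem of \cite{Gia} establishes Conjecture A for symmetric groups. The $p$-solvable case follows from work of Turull, Rizo and Geck (see \cite{Riz} and the introduction of \cite{Gia}). Hung, Mart\'inez and Navarro \cite{HMN} reduced the conjecture to an inductive condition on quasisimple groups. They verified this condition for $p=2$, for groups of Lie type in characteristic $p$, and for exceptional groups of Lie type. Sporadic groups are considered in \cite{HMN} and, by computer, in \cite{GT}. A consequence of Conjecture A on sums of squares of degrees was proved by Law \cite{Law}. For odd primes, the inductive condition remained to be proved for the classical groups and for the covering groups of the alternating groups.

We settle the conjecture.

\begin{thm}\label{thm:A}
Conjecture A holds for every finite group and every prime.
\end{thm}

The proof uses the classification of finite simple groups through \cite{HMN} and \cite{CS26}. For classical groups we keep the bijection constructed by Malle, Cabanes and Sp\"ath, and we identify its local degrees with the degrees of certain Lusztig restrictions. The main step is Theorem \ref{thm:lusztig}, which bounds these by the global degrees. For alternating groups we estimate the number of standard skew tableaux, and we treat spin characters block by block. Groups with cyclic Sylow $p$-subgroups are handled by the Green correspondence and a theorem of Koshitani and Sp\"ath \cite{KS}. For finitely many further simple groups, including the sporadic ones, we use published tables.

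Giannelli also proposed a version for blocks. Here $\Irr_0(B)$ is the set of height zero characters in $B$.

\begin{conjB}
If $B$ is a $p$-block of a finite group and $b$ is its Brauer correspondent, then there is a bijection $\varepsilon:\Irr_0(B)\to\Irr_0(b)$ with $\varepsilon(\chi)(1)\leq\chi(1)$ for all $\chi\in\Irr_0(B)$.
\end{conjB}

This is known for $p$-solvable groups \cite{MR} and for cyclic and Klein four defect groups \cite{Lin}. For symmetric groups, the methods of \cite{Gia} cover the blocks of maximal defect, and the other blocks are left open there. Our argument applies to all of them.

\begin{thm}\label{thm:B}
Conjecture B holds for every block of every symmetric group.
\end{thm}

Conjecture B implies the Alperin--McKay conjecture, and we do not prove it in general.

\section{Background and Notation}\label{sec:2}

\subsection{The inductive condition}\label{sec:ind}
Let $S$ be a quasisimple group such that $p$ divides $|S/Z(S)|$. Let $P\in\mathrm{Syl}_p(S)$, let $A=\mathrm{Aut}(S)_P$, and let $M$ be an $A$-stable subgroup with $N_S(P)\leq M<S$. For $\chi\in\Irr(S)$ and $\psi\in\Irr(M)$ we write $\chi\sim\psi$ if $A_\chi=A_\psi$ and
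$$(S\rtimes A_\chi,S,\chi)\geq_c(M\rtimes A_\chi,M,\psi)$$
in the sense of \cite[Definition 10.14]{Nav}. This means that there are projective representations of $S\rtimes A_\chi$ and $M\rtimes A_\chi$, associated with $\chi$ and $\psi$, whose factor sets agree on $M\rtimes A_\chi$ and which are given by the same scalars on the centraliser of $S$.

An $A$-equivariant bijection $\Omega:\Irrp(S)\to\Irrp(M)$ is \emph{good} if $\chi\sim\Omega(\chi)$ for all $\chi$. We say that $S$ \emph{satisfies} (iG) if, for some $M$, there is a good bijection with $\Omega(\chi)(1)\leq\chi(1)$ for all $\chi$.

Good bijections preserve central characters, that is, the character of $Z(S)$ lying below. If $\mathrm{Out}(S)$ is cyclic, then every $A$-equivariant bijection preserving central characters is good (see \cite[Section 1]{CS26}). A good bijection for a universal covering group induces one for each quasisimple quotient, since automorphisms lift and the projective representations descend. Hence (iG) passes to these quotients.

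\begin{thm}[{\cite[Sections 3--5]{HMN}}]\label{thm:HMN}
\
\begin{itemize}
\item[(a)] If every $S$ as above with cyclic centre satisfies {\rm (iG)}, then Conjecture A holds for the prime $p$ and all finite groups.
\item[(b)] Such a group $S$ satisfies {\rm (iG)} if $p=2$, if $S/Z(S)$ is of Lie type in characteristic $p$, or if $S/Z(S)$ is of exceptional Lie type.
\end{itemize}
\end{thm}

\begin{thm}[{\cite[Theorem B]{CS26}, \cite[Theorem 1.1]{KS}}]\label{thm:CS}
There is a good bijection with $M=N_S(P)$. If $p$ is odd and $P$ is cyclic, it can be chosen to send the characters of each block to characters of the Brauer correspondent.
\end{thm}

We also need the Green correspondence \cite[Chapters 4 and 5]{NT}. Let $G$ be a finite group, $P\in\mathrm{Syl}_p(G)$ and $N=N_G(P)$. Let $V$ be a lattice, over a large enough complete discrete valuation ring, affording some $\chi\in\Irrp(G)$. Then $V$ is indecomposable with vertex $P$, and $V_N$ has exactly one indecomposable summand with vertex $P$. This summand determines $V$, and it lies in the Brauer correspondent $b$ of the block of $\chi$. In particular $\chi_N$ has a constituent in $b$.

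\subsection{Partitions and Sylow normalisers}\label{sec:sym}
We refer to \cite{JK,Ols76,Ols93} for the following facts. Let $P_n\in\mathrm{Syl}_p(S_n)$ and $N_n=N_{S_n}(P_n)$. If $n=\sum_k a_kp^k$ is the $p$-adic expansion, then $N_n=\prod_k N_{a_kp^k}$ and $N_{a_kp^k}=N_{p^k}\wr S_{a_k}$.

Let $p$ be odd and let $m=p^k$ with $k\geq1$. Then $N_m/P_m'\cong(C_p\rtimes C_{p-1})^k$. Each factor $C_{p-1}$ is generated by a product of $p^{k-1}$ disjoint $(p-1)$-cycles, which is an odd permutation. Thus we can write
$$\Irrp(N_m)=\{\theta_0,\ldots,\theta_{m-1}\},\qquad \theta_0=1,\qquad \theta_{m-1-i}=\sgn\cdot\theta_i.$$
The character with index $*=(m-1)/2$ has degree $(p-1)^k\leq m-1$, and all the others have degree at most $(p-1)^{k-1}$.

Let $1\leq a<p$, and let $\cM$ be the set of $m$-tuples $\mu=(\mu^0,\ldots,\mu^{m-1})$ of partitions of total size $a$. We put $\mu'=((\mu^{m-1})',\ldots,(\mu^0)')$. The usual description of the characters of a wreath product gives $\Irrp(N_{am})=\{\psi_\mu\mid\mu\in\cM\}$, where
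\begin{equation}\label{eq:wreath}
\psi_\mu(1)=a!\prod_i\frac{\theta_i(1)^{|\mu^i|}f^{\mu^i}}{|\mu^i|!},\qquad \sgn\cdot\psi_\mu=\psi_{\mu'}.
\end{equation}
Here $f^\tau$ is the number of standard tableaux of a straight or skew shape $\tau$.

For an $m$-core $\gamma$, let $\cP(\gamma,m,a)$ be the set of partitions with $m$-core $\gamma$ and $m$-weight $a$. The $m$-quotient, computed with $\beta$-sets of size divisible by $m$, is a bijection $Q:\cP(\gamma,m,a)\to\cM$. It satisfies $Q(\lambda')=Q(\lambda)'$.

Let $B$ be the $p$-block of $S_n$ with core $\kappa$ and weight $w$, where $p$ is now any prime, and write $pw=\sum_{k\geq1}a_kp^k$. Its Brauer correspondent $b$ is a block of $N_{pw}\times S_{n-pw}$, and
$$\Irr_0(b)=\{\psi\times\chi^\kappa\mid\psi\in\Irrp(N_{pw})\}.$$
Olsson \cite{Ols76} proved that $|\Irr_0(B)|=|\Irr_0(b)|$. He also showed that $\chi^\lambda\in\Irr(B)$ has height zero if and only if the $p^{k+1}$-core of $\lambda$ has $p^k$-weight $a_k$ for every $k\geq1$.

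\subsection{Spin characters}\label{sec:spin}
Let $\wt S_n$ be a double cover of $S_n$, and let $\wt H$ be the preimage of $H\leq S_n$. A \emph{spin character} of $\wt H$ is an irreducible character that is nontrivial on the central subgroup of order $2$. Its \emph{class} is the set $\{\chi,\sgn\cdot\chi\}$. Two spin characters have the same \emph{type} if their classes have the same size. We let $\delta(\chi)$ be the sum of the squares of the degrees in the class of $\chi$. The sum of $\delta$ over all classes is $|H|$. We use the following facts \cite{HH,MO}.

\smallskip
\noindent\textbf{(S1)} If $H_1$ and $H_2$ have disjoint supports, then the classes of the preimage of $H_1\times H_2$ are the reduced Clifford products $\varphi_1\circledast\varphi_2$ of the classes of $\wt H_1$ and $\wt H_2$. Such a product lies over $\varphi_1$ and $\varphi_2$, and $\delta(\varphi_1\circledast\varphi_2)=\delta(\varphi_1)\delta(\varphi_2)$.

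\smallskip
\noindent\textbf{(S2)} If $\varphi$ is a constituent of a restriction of $\chi$, then $\delta(\varphi)\leq\delta(\chi)$. (If $\chi$ is fixed by $\sgn$ and $\varphi$ is not, then $\chi(1)\geq2\varphi(1)$. The other cases are clear.)

\smallskip
\noindent\textbf{(S3)} The classes $\langle\lambda\rangle$ of $\wt S_n$ are labelled by the partitions $\lambda$ of $n$ into distinct parts. The type of $\langle\lambda\rangle$ is determined by the parity of the number $\ell(\lambda)$ of parts. We have $\delta(\langle\lambda\rangle)=2^{n-\ell(\lambda)}g_\lambda^2$, where $g_\lambda$ is the number of standard shifted tableaux of shape $\lambda$.

\smallskip
\noindent\textbf{(S4)} Let $p\leq n$ be odd. The spin blocks of $\wt S_n$ of maximal defect are stable under $\sgn$ and are determined by $p$-bar cores \cite{Hum,Cab}. Such a block and its Brauer correspondent contain equally many classes of $p'$-degree of each type. Indeed, $x$ classes of size one and $y$ classes of size two account for $x+2y$ characters of the group and $2x+y$ characters of its even subgroup, and the Alperin--McKay conjecture holds for both $\wt S_n$ and $\wt A_n$ by \cite{MO}.

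\subsection{Classical groups}\label{sec:lie}
Our references are \cite{DM,GM}. Algebraic groups are written in bold, and the same letter in italics denotes the group of fixed points under a Frobenius endomorphism $F$. We write $|X|_{q'}$ for the part of $|X|$ prime to $q$, and $\sR$ for Lusztig restriction. For a Levi subgroup $\bL$ of $\bG$ we put $W_G(\bL)=N_G(\bL)/L$.

Let $\bG_0$ be simple and simply connected over $\mathbb F_q$, of type $A$, ${}^2A$, $B$, $C$, $D$ or ${}^2D$. Let $\bG_0\leq\bG$ be a regular embedding. Let $p$ be an odd prime not dividing $q$, and let $d$ be the order of $q$ modulo $p$. Choose a Sylow $d$-torus $\bS$ of $\bG$, and put
$$\bL=C_\bG(\bS),\qquad N=N_G(\bS)=N_G(\bL),\qquad N_0=N\cap G_0.$$
The dual of $\bL$ is $\bL^*=C_{\bG^*}(\bS^*)$, for a Sylow $d$-torus $\bS^*$ of $\bG^*$. If $d\leq2$, then $\bL$ is a torus.

By Jordan decomposition, each $\chi\in\Irr(G)$ has a label $(s,\psi)$. Here $s\in G^*$ is semisimple, $\psi$ is a unipotent character of $\bH^F$ for the connected group $\bH=C_{\bG^*}(s)$, and $\chi(1)=|G^*:H|_{q'}\psi(1)$. When $s\in L^*$ we put $\bH_0=\bH\cap\bL^*$. This is the centraliser in $\bH$ of its Sylow $d$-torus $\bS^*$.

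Let $\lambda$ be a unipotent character of $H_0$. By \cite[Theorem 3.2]{BMM}, the $d$-Harish-Chandra series of $(\bH_0,\lambda)$ is parametrised by $\Irr(W_H(\bH_0)_\lambda)$. If $\psi$ corresponds to $\eta$, then $\sR_{\bH_0}^{\bH}\psi$ is $\pm\eta(1)$ times the sum of the conjugates of $\lambda$. Hence
\begin{equation}\label{eq:BMM}
|\sR_{\bH_0}^{\bH}\psi(1)|=|W_H(\bH_0):W_H(\bH_0)_\lambda|\,\eta(1)\lambda(1).
\end{equation}

We need the form of the bijection used in the proof of the McKay conjecture. As usual, $\SL_n(-q)$ and $\GL_n(-q)$ denote unitary groups.

\begin{thm}[Malle, Cabanes, Sp\"ath]\label{thm:MCS}
Assume that $G_0$ is the universal covering group of a simple group and that its Sylow $p$-subgroups are not cyclic. Exclude the case where $p=3$ and $G_0=\SL_3(u)$ with $u=\pm q\equiv4,7\pmod 9$. Then $N_0$ contains the normaliser of a Sylow $p$-subgroup of $G_0$.

If moreover $G_0\neq\Sp_4(2^f)$, then there is a good bijection $\Omega:\Irrp(G_0)\to\Irrp(N_0)$ with the following property. For each $\chi_0\in\Irrp(G_0)$ there are $\chi\in\Irr(G)$ above $\chi_0$ and $\varphi\in\Irr(N)$ above $\Omega(\chi_0)$ such that:
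\begin{itemize}
\item[(a)] $\chi$ has label $(s,\psi)$ with $s\in L^*$, and $\psi$ is the character in the series of some $(\bH_0,\lambda)$ corresponding to some $\eta\in\Irr(W_H(\bH_0)_\lambda)$;
\item[(b)] $\varphi=(\hat\theta\eta)^N$, where $\theta\in\Irr(L)$ has label $(s,\lambda)$, $\hat\theta$ is an extension of $\theta$ to $N_\theta$, and $N_\theta/L$ is identified with $W_H(\bH_0)_\lambda$.
\end{itemize}
\end{thm}

The first assertion is \cite[Theorem 5.14]{Mal}. The map $\chi\mapsto\varphi$ comes from \cite{Mal}, and its equivariant form is constructed in \cite{CS13} and \cite[Section 6]{CS17a}. The bijection $\Omega$ is obtained from it by passing to constituents, in the proof of Sp\"ath's criterion \cite[Theorem 2.12]{Sp12}; see also \cite[Theorem 2.4]{CS19}. The hypotheses of these constructions are verified in \cite{CS13,CS17a,MS,CS17b,CS19,Sp25,CS26}, as summarised in \cite[Section 1]{CS26}.

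Finally, suppose that $d\geq3$, so that $p\geq5$. We recall the structure of $\bL$ from \cite[Section 3.A]{BMM} and \cite[Section 3.5]{GM}. Let $X_n$ denote the type of $G$.
\begin{itemize}
\item If $X_n=\GL_n(u)$ with $u=\pm q$, let $e\geq3$ be the order of $u$ modulo $p$, and put $c=e$.
\item If $X_n$ is $B_n$, $C_n$, $D_n$ or ${}^2D_n$, let $e\geq2$ be the order of $q^2$ modulo $p$, and put $c=2e$.
\end{itemize}
Put $y=q^e\geq 4$, and let $\sigma=\pm1$ satisfy $y\equiv\sigma\pmod p$. Then $L$ has type $\GL_1(\sigma y)^a\times X_r$, where $n=ae+r$ and $p\nmid|X_r|$. We have $0\leq r<e$, except that $r=e$ is possible in the types $D$ and ${}^2D$. The group $W_G(\bL)$ is $C_c\wr S_a$, except that it has index $2$ in this group in the types $D$ and ${}^2D$ with $r=0$.

We call a Levi subgroup $\bM\geq\bL$ \emph{standard} if it has type
$$\GL_{b_1}(\sigma y)\times\cdots\times\GL_{b_h}(\sigma y)\times X_{n-e(b_1+\cdots+b_h)},$$
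with each of the first $h$ factors containing $b_i$ of the factors $\GL_1(\sigma y)$. The $i$th factor contributes $S_{b_i}$ to $W_M(\bL)$. Every $p$-element of $L$ is central in $\bL$, since $p$ divides neither $|X_r|$ nor $|Z([\bL,\bL])|$. Its nontrivial eigenvalues on the natural module form Frobenius orbits of length $d$, so its connected centraliser is standard. The same statements hold in $\bG^*$.

\section{Preliminary results}

\subsection{Modifying a good bijection}
We keep the notation of Section \ref{sec:ind} and take $M=N=N_S(P)$.

\begin{lem}\label{lem:extend}
Let $\cU\subseteq\Irrp(S)$ be $A$-stable. Let $\chi\mapsto\chi^*$ be an injective $A$-equivariant map $\cU\to\Irrp(N)$ such that $[\chi_N,\chi^*]=1$. Then this map extends to a good bijection. If both the map and some good bijection respect the Brauer correspondence, then so does a suitable extension.
\end{lem}
\begin{proof}
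For $\chi\in\cU$ we have $A_\chi=A_{\chi^*}$. Restrict a projective representation associated with $\chi$ to $N\rtimes A_\chi$, acting on the $\chi^*$-isotypic subspace. This shows that $\chi\sim\chi^*$.

Two projective representations associated with the same character differ, up to similarity, by a scalar function on the quotient $(S\rtimes A_\chi)/S\cong(N\rtimes A_\chi)/N$. So if $\chi\sim\psi$, either of the two projective representations may be prescribed. It follows that $\chi\sim\psi$, $\chi_1\sim\psi$ and $\chi_1\sim\psi_1$ together imply $\chi\sim\psi_1$.

Let $\Omega$ be a good bijection. Given $\chi_0\notin\cU$, define $\chi_1,\chi_2,\ldots\in\cU$ by $\chi_{i+1}^*=\Omega(\chi_i)$ for as long as this is possible. These characters are distinct, so the sequence stops at some $\chi_j$. Send $\chi_0$ to $\Omega(\chi_j)$. This extends $*$ to an equivariant bijection, which is good by the previous paragraph. The assertion on blocks is clear from the construction.
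\end{proof}

Put $X=S/Z(S)$, and let $\bar P$ be the image of $P$ in $X$. Let $i_p(X)=|N_X(\bar P):\bar P|$, and let $m(X)$ be the least degree of a nontrivial irreducible character of the universal cover of $X$. The criterion in part (a) of the next lemma is also used in \cite{HMN}.

\begin{lem}\label{lem:crude}
\
\begin{itemize}
\item[(a)] If $\psi(1)\leq\chi(1)$ for all $\psi\in\Irrp(N)$ and all nontrivial $\chi\in\Irrp(S)$, then $S$ satisfies {\rm (iG)}.
\item[(b)] The degree of each $\psi\in\Irrp(N)$ divides $i_p(X)$. The squares of the degrees of those $\psi$ with a given central character add up to at most $i_p(X)|\bar P:\bar P'|$.
\end{itemize}
In particular, $S$ satisfies {\rm (iG)} if $i_p(X)\leq m(X)$.
\end{lem}
\begin{proof}
For (a), use Theorem \ref{thm:CS} and apply Lemma \ref{lem:extend} to $1_S\mapsto1_N$. For (b), note that $\Irrp(N)=\Irr(N/P')$. The group $N/P'$ has the abelian normal subgroup $PZ(S)/P'$ of index $i_p(X)$, so It\^o's theorem gives the first claim. The second holds because $|N:P'Z(S)|=i_p(X)|\bar P:\bar P'|$.
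\end{proof}

Without the conditions on automorphisms, the next statement is due to Linckelmann \cite{Lin}.

\begin{prop}\label{prop:cyclic}
If $p$ is odd and $P$ is cyclic, then $S$ satisfies {\rm (iG)}.
\end{prop}
\begin{proof}
For $\chi\in\Irrp(S)$, let $b$ be the Brauer correspondent of its block, and let $\chi^*\neq0$ be the part of $\chi_N$ lying in $b$. Let $\cU$ be the set of those $\chi$ for which $P\leq\ker\chi^*$.

Let $V$ be a lattice affording some $\chi\in\cU$. The $b$-component of $V_N$ is a lattice for the $p'$-group $N/P$. It is therefore a direct sum of irreducible lattices with vertex $P$, each determined by its character. By the Green correspondence there is only one summand, and it determines $V$. So $\chi^*$ is irreducible and determines $\chi$. By Theorem \ref{thm:CS} and Lemma \ref{lem:extend}, the map $*$ on $\cU$ extends to a good bijection $\Omega$ that respects the Brauer correspondence. Clearly $\Omega(\chi)(1)\leq\chi(1)$ for $\chi\in\cU$.

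Write $C=C_S(P)=P\times K$, and let $b$ cover $\theta\in\Irr(K)$. Every character in $b$ has degree at most $|N:C|\theta(1)$. Equality holds for those that are nontrivial on $P$, because $N/C$ acts freely on the nontrivial characters of $P$. If $\chi\notin\cU$, then $\chi_N$ contains such a character. Thus $\Omega(\chi)(1)\leq\chi(1)$ in this case too.
\end{proof}

\subsection{Standard and shifted tableaux}
A \emph{line} of a skew diagram is one of its rows or columns. We put
$$g(n,j)=\frac1{j+1}\binom nj=\frac1{n+1}\binom{n+1}{j+1}.$$
This is nondecreasing in $j$ for $0\leq j\leq n/2$. For straight shapes, estimates of the following kind go back to Rasala \cite{Ras}.

\begin{lem}\label{lem:skew}
Let $\tau$ be a skew diagram with $n$ boxes, and let $0\leq j\leq n/2$. If every line of $\tau$ has at most $n-j$ boxes, then $f^\tau\geq g(n,j)$.
\end{lem}
\begin{proof}
Give the boxes their usual partial order. Then $f^\tau=\sum_xf^{\tau\setminus x}$, where $x$ runs either over the maximal boxes or over the minimal boxes. If there is only one box of each kind, then $\tau$ is a rectangle.

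We first show by induction on $n$ that if $\tau$ has a line $\rho$ with exactly $R\geq n/2$ boxes, then $f^\tau\geq f^{(R,n-R)}$. We may assume that $\rho$ is a row and that $\tau\neq\rho$. Some maximal or minimal box $x$ then lies outside $\rho$, since otherwise $\tau$ would be a rectangle with two opposite corners in $\rho$. By symmetry, let $x$ be maximal. If $R=n/2$, removing $x$ gives $f^\tau\geq f^{(R,R-1)}=f^{(R,R)}$. If $R>n/2$, then the last box of $\rho$ is also maximal, since otherwise the next row would have at least $R$ boxes. Hence
$$f^\tau\geq f^{(R,n-R-1)}+f^{(R-1,n-R)}=f^{(R,n-R)}.$$

For $i\leq n/2$ we have $f^{(n-i,i)}=\binom ni\frac{n-2i+1}{n-i+1}\geq g(n,i)$. So the lemma holds if some line has at least $n/2$ boxes.

Suppose now that all lines have fewer than $n/2$ boxes. Put $g_n=g(n,\lfloor n/2\rfloor)$, and note that $g_n\leq2g_{n-1}$. We show that $f^\tau\geq g_n$. If $\tau$ has two maximal or two minimal boxes, then the lemma for $n-1$ gives $f^\tau\geq2g_{n-1}$. Otherwise $\tau$ is a $u\times v$ rectangle with $u,v\geq3$. By the hook formula, adding a column to such a rectangle multiplies the number of standard tableaux by
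$$\prod_{i=1}^u\frac{uv+i}{v+i}\geq2^u,$$
and similarly for adding a row. Since $f^{(3,3,3)}=42>g_9$, we are done.
\end{proof}

\begin{lem}\label{lem:shifted}
Let $\lambda$ be a partition of $n\geq5$ into distinct parts. Then $\delta(\langle\lambda\rangle)\geq2^{n-1}$. If $n\geq7$ and $\lambda\neq(n)$, then $\delta(\langle\lambda\rangle)\geq9\cdot2^{n-2}$.
\end{lem}
\begin{proof}
Let $\ell=\ell(\lambda)$. By (S3) we must bound $g_\lambda^2/2^{\ell-1}$ below by $1$ and by $9/2$, respectively. The diagram of $\lambda$ contains the shifted staircase with $\ell$ rows, which has $\ell(\ell+1)/2$ boxes on $2\ell-1$ antidiagonals. We may fill the antidiagonals one after another, each in any order. Since $k!\geq2^{k-1}$, this gives $g_\lambda\geq2^{(\ell-1)(\ell-2)/2}$, and so $g_\lambda^2/2^{\ell-1}\geq2^{(\ell-1)(\ell-3)}$.

This proves both claims for $\ell\geq4$, and the first for $\ell\in\{1,3\}$. The other cases follow from $g_{(3,1)}=2$, $g_{(4,1)}=3$ and $g_{(4,2,1)}=7$.
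\end{proof}

\subsection{Degrees of Lusztig restrictions}
We use the notation of Section \ref{sec:lie}. The first lemma holds for any connected reductive group $\bG$ with connected centre.

\begin{lem}\label{lem:formula}
Let $\chi\in\Irr(G)$ have label $(s,\psi)$. If no $G^*$-conjugate of $s$ lies in $L^*$, then $\sR_\bL^\bG\chi=0$. If $s\in L^*$, then
$$|\sR_\bL^\bG\chi(1)|=\frac{|W_G(\bL)|}{|W_H(\bH_0)|}\,|L^*:H_0|_{q'}\,|\sR_{\bH_0}^{\bH}\psi(1)|.$$
\end{lem}
\begin{proof}
The first claim holds because Lusztig restriction respects Lusztig series. Write the regular character of $L$ as $\sum_t\rho_t$, where $t$ runs over the semisimple classes of $L^*$ and $\rho_t$ is the part in the series of $t$. Then $\sR_\bL^\bG\chi(1)=\sum_t[\chi,R_\bL^\bG\rho_t]$, and only the $G^*$-conjugates $t$ of $s$ contribute.

The unipotent part $\rho$ of the regular character of $H_0$ is uniform, say $\rho=\sum_\bT c_\bT R_\bT^{\bH_0}(1)$. Jordan decomposition in $\bL$ gives $\rho_s=\pm|L^*:H_0|_{q'}\sum_\bT c_\bT R_\bT^\bL(s)$. We also have $[\chi,R_\bT^\bG(s)]=\pm[\psi,R_\bT^\bH(1)]$, with a sign independent of $\bT$. By transitivity of Lusztig induction,
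$$[\chi,R_\bL^\bG\rho_s]=\pm|L^*:H_0|_{q'}\,[\psi,R_{\bH_0}^\bH\rho]=\pm|L^*:H_0|_{q'}\,\sR_{\bH_0}^\bH\psi(1).$$

The Sylow $d$-tori of $\bH$ are $H$-conjugate. Hence every $G^*$-conjugate of $s$ in $L^*$ is conjugate to $s$ under $N_{G^*}(\bS^*)$. These elements therefore form $|W_G(\bL)|/|W_H(\bH_0)|$ classes of $L^*$. All these classes contribute equally, because $R_\bT^\bG(t)$ depends only on the $G^*$-class of $(\bT,t)$.
\end{proof}

The idea of evaluating a degree polynomial at a $d$th root of unity is taken from \cite[Section 5]{BMM}.

\begin{lem}\label{lem:torus}
Let $\bK$ be a connected reductive group over $\mathbb F_q$ in which the centraliser $\bT$ of a Sylow $d$-torus is a torus. Assume that $q\geq3$, or that $\bK$ is a direct product of $e$ simple groups permuted cyclically by $F$ with $q^e\geq3$. Then $|\sR_\bT^\bK\alpha(1)|\leq\alpha(1)$ for every $\alpha\in\Irr(K)$.
\end{lem}
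\begin{proof}
Put $e=1$ in the first case. Let $W$ be the Weyl group of $\bK$, and let $\bT_w$ be a maximal torus of type $w\in W$. Let $I_w(x)$ be the polynomial whose value at $q$ is the signed index $R_{\bT_w}^\bK(1)(1)=\pm|K:T_w|_{q'}$. The degree polynomial of $\alpha$ is
$$D_\alpha(x)=\frac1{|W|}\sum_{w\in W}\sR_{\bT_w}^\bK\alpha(1)\cdot I_w(x).$$
It satisfies $D_\alpha(q)=\alpha(1)$, and it divides the order polynomial of $\bK$ \cite[Section 2.3]{GM}. Its roots therefore lie in the closed unit disc. Each $I_w$ is a polynomial in $x^e$, so $D_\alpha$ is a constant times a product of factors $x^e-z$ with $|z|\leq1$.

Let $\zeta$ be a primitive $d$th root of unity. Then $I_w(\zeta)=0$ unless $\bT_w$ contains a Sylow $d$-torus, and in that case $\bT_w$ is $K$-conjugate to $\bT$. So $D_\alpha(\zeta)$ is $\sR_\bT^\bK\alpha(1)$ times a constant independent of $\alpha$. Taking $\alpha=1_K$ shows that the constant is $1$. Finally $|\zeta^e-z|\leq2\leq|q^e-z|$ whenever $|z|\leq1$, and hence $|D_\alpha(\zeta)|\leq D_\alpha(q)$.
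\end{proof}

\begin{lem}\label{lem:index}
If $d\geq3$ and $\bM$ is standard, then $|G:M|_{q'}\geq|W_G(\bL):W_M(\bL)|$.
\end{lem}
\begin{proof}
Both sides are multiplicative in chains of subgroups. Splitting off one linear factor at a time, we may assume that $M$ has type $\GL_b(\sigma y)\times X_{n-be}$. The right-hand side is then $c^b\binom ab$, except that it is $c^a/2$ in the types $D$ and ${}^2D$ when $r=0$ and $b=a$.

Let $\Gamma$ be the absolute value of the Gaussian binomial coefficient $\left[{a\atop b}\right]$ evaluated at $\sigma y$. The roots of this polynomial are roots of unity, its value at $1$ is $\binom ab$, and $y\geq4$. As in the previous proof, it follows that $\Gamma\geq\binom ab$. Let $I$ be the set of integers $i$ with $n-be<i\leq n$ and $e\nmid i$. It is the disjoint union of $b$ sets of size $e-1$.

In the types $A$ and ${}^2A$, the order formulas give $|G:M|_{q'}=\Gamma\prod_{i\in I}|u^i-1|$. Any $e-1$ of these factors have product at least $\prod_{i=1}^{e-1}(2^i-1)\geq e$, since $e\geq3$. This gives the result.

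In the types $B$ and $C$ we have
$$|G:M|_{q'}=\Gamma\prod_{j=a-b+1}^a(y^j+\sigma^j)\prod_{i\in I}(q^{2i}-1)\geq\Gamma\cdot3^b\cdot3^{(e-1)b}\geq\binom ab(2e)^b.$$

In the types $D$ and ${}^2D$ with $r\geq1$, the index is the corresponding index for $B_{n-1}$ times a factor $(q^n\pm1)/(q^{n-be}\pm1)\geq1$. The parameter $a$ is the same for $B_{n-1}$, so the same bound applies. If $r=0$, then
$$|G:M|_{q'}=\Gamma\prod_{j=\max(1,a-b)}^{a-1}(y^j+\sigma^j)\prod_{i\in I}(q^{2i}-1).$$
This is at least $\Gamma\cdot3^be^b$ if $b<a$, and at least $3^{a-1}e^a\geq(2e)^a/2$ if $b=a$.
\end{proof}

\begin{thm}\label{thm:lusztig}
Assume that $(q,p)\neq(2,3)$. Then $|\sR_\bL^\bG\chi(1)|\leq\chi(1)$ for every $\chi\in\Irr(G)$.
\end{thm}
\begin{proof}
If $d\leq2$, then $q\geq3$ and $\bL$ is a torus, so Lemma \ref{lem:torus} applies. Let $d\geq3$, and let $(s,\psi)$ be the label of $\chi$. By Lemma \ref{lem:formula} we may assume that $s\in L^*$.

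We first remove the $p$-part $s_p$ of $s$. The group $\bM^*=C_{\bG^*}(s_p)$ is standard, and we let $\bM\geq\bL$ be its dual. We have $C_{\bM^*}(s_{p'})=\bH$ and $C_{\bL^*}(s_{p'})=\bH_0$. Let $\chi_1\in\Irr(M)$ have label $(s_{p'},\psi)$. Applying Lemma \ref{lem:formula} to $\bG$ and to $\bM$, we obtain
$$\chi(1)=|G:M|_{q'}\,\chi_1(1),\qquad|\sR_\bL^\bG\chi(1)|=|W_G(\bL):W_M(\bL)|\,|\sR_\bL^\bM\chi_1(1)|.$$
By Lemma \ref{lem:index}, it suffices to prove that $|\sR_\bL^\bM\chi_1(1)|\leq\chi_1(1)$.

Choose $x\in Z(\bL)^F$ of order $p$ that is nontrivial in each of the $a$ factors $\GL_1(\sigma y)$, and put $\bK=C_\bM^\circ(x)$. This is a standard Levi subgroup whose last factor is $X_r$. The constituents of $\sR_\bL^\bM\chi_1$ lie in Lusztig series of $p'$-elements, so they have the central $p$-element $x$ in their kernels. The character formula for Lusztig restriction \cite[Corollary 12.5]{DM} now gives
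$$\sR_\bL^\bM\chi_1(1)=\sR_\bL^\bM\chi_1(x)=\sR_\bL^\bK\big((\chi_1)_K\big)(x).$$
Write $(\chi_1)_K=\sum_i\alpha_i$ with $\alpha_i\in\Irr(K)$. Since $x$ is central in $\bK$, the value $\sR_\bL^\bK\alpha_i(x)$ is a root of unity times $\sR_\bL^\bK\alpha_i(1)$. It therefore suffices to prove that
\begin{equation}\label{eq:K}
|\sR_\bL^\bK\alpha(1)|\leq\alpha(1)\quad\text{for all }\alpha\in\Irr(K).
\end{equation}

The group $[\bK,\bK]$ is simply connected, so it is a direct product $[\bL,\bL]\times\bK_1\times\cdots\times\bK_h$ with $K_i\cong\SL_{b_i}(\sigma y)$. Each nontrivial $\bK_i$ is a product of $e$ simple groups permuted cyclically by $F$. Moreover $\bL\cap\bK_i$ is a torus, and it is the centraliser of a Sylow $d$-torus of $\bK_i$. Lusztig restriction commutes with restriction to the derived subgroup and with direct products \cite[Section 3.3]{GM}, and it is the identity on the factor $[\bL,\bL]$. Since $q^e\geq4$, inequality \eqref{eq:K} follows from Lemma \ref{lem:torus} applied to each $\bK_i$.
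\end{proof}

\section{A proof of Theorem \ref{thm:B}}\label{sec:B}

As in \cite{Gia}, we work with one $p$-adic digit at a time, and we sort partitions by the longest line in their quotient. Lemma \ref{lem:skew} allows us to do this for cores of any size.

\begin{prop}\label{prop:digit}
Let $p$ be odd, let $m=p^k$ with $k\geq1$, and let $1\leq a<p$. There are bijections $\varepsilon_\gamma:\cP(\gamma,m,a)\to\Irrp(N_{am})$, one for each $m$-core $\gamma$, such that
$$\varepsilon_\gamma(\lambda)(1)\leq f^{\lambda/\gamma}\qquad\text{and}\qquad\varepsilon_{\gamma'}(\lambda')=\sgn\cdot\varepsilon_\gamma(\lambda)$$
for all $\lambda\in\cP(\gamma,m,a)$.
\end{prop}
\begin{proof}
If $\gamma\neq\gamma'$, we construct $\varepsilon_\gamma$ and use the second formula to define $\varepsilon_{\gamma'}$. So that formula needs attention only when $\gamma=\gamma'$.

For $\mu\in\cM$, define $t(\mu)$ so that $a-t(\mu)$ is the length of the longest line among the components of $\mu$. Let $\cM_t=\{\mu\in\cM\mid t(\mu)=t\}$. We begin with estimates on both sides.

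Suppose that $Q(\lambda)\in\cM_0$. Then $\lambda/\gamma$ is a rim hook of length $am$. As $\gamma$ is an $m$-core, this rim hook is a line only for $\lambda_0=\gamma+(am)$ and $\lambda_1=\gamma\cup(1^{am})$. In all other cases, Pieri's rule shows that the skew character $\chi^{\lambda/\gamma}$ has no linear constituent. Since $am\neq4$, we get
\begin{equation}\label{eq:t0}
f^{\lambda/\gamma}\geq am-1\quad\text{if }Q(\lambda)\in\cM_0\text{ and }\lambda\notin\{\lambda_0,\lambda_1\}.
\end{equation}
If $\gamma=\gamma'$, then $\lambda_0'=\lambda_1$.

Suppose that $Q(\lambda)\in\cM_t$. A $\beta$-set for $\lambda$ arises from one for $\gamma$ by increasing each element by at most $(a-t)m$. So the $i$th largest element increases by at most this amount, and every row of $\lambda/\gamma$ has at most $(a-t)m$ boxes. By conjugation, the same holds for columns. Lemmas \ref{lem:skew} and \ref{lem:num1} give
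\begin{equation}\label{eq:t1}
f^{\lambda/\gamma}\geq
\begin{cases}
(a-1)(m-1)^a&\text{if }t\geq1,\\
a!\,(m-1)^a&\text{if }t\geq2\text{ and }a\geq5.
\end{cases}
\end{equation}

On the local side, let $\mu\in\cM$ and $b=|\mu^*|$. From \eqref{eq:wreath} and $a<p$ we obtain
$$\psi_\mu(1)\leq\frac{a!}{b!}\,f^{\mu^*}\,\frac{(p-1)^{ka}}{(p-1)^{a-b}}\leq f^{\mu^*}(m-1)^a.$$
For $a\geq2$ it follows that
\begin{equation}\label{eq:loc}
\psi_\mu(1)\leq
\begin{cases}
(a-1)(m-1)^a&\text{if }t(\mu)\leq1\text{ or }a\leq4,\\
a!\,(m-1)^a&\text{always.}
\end{cases}
\end{equation}

\textbf{Case 1.} Let $a=1$. Choose any bijection sending $\lambda_0$ to $1$ and $\lambda_1$ to $\sgn$. If $\gamma=\gamma'$, it can be chosen compatible with the two involutions, since each of them has exactly one fixed point. All local degrees are at most $m-1$, so \eqref{eq:t0} gives the inequality.

\textbf{Case 2.} Let $a\geq2$. Let $Y_0$ consist of the four tuples with $(a)$ or $(1^a)$ in position $0$ or $m-1$. Let $Y_1$ consist of the $m-2$ tuples with $(a-1)$ in position $0$ and $(1)$ in one of the positions $1,\ldots,m-2$, together with their images under $\mu\mapsto\mu'$. Then $\psi_\mu(1)=1$ for $\mu\in Y_0$, and $\psi_\mu(1)\leq a(m-1)<am$ for $\mu\in Y_1$.

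The sets $\cM_0$ and $Y_0\cup Y_1$ are subsets of $\cM_0\cup\cM_1$ of size $2m$. The involution $\mu\mapsto\mu'$ acts freely on both. Hence there is a permutation $\pi$ of $\cM$ such that:
\begin{itemize}
\item $\pi$ fixes every $\mu$ with $t(\mu)\geq2$;
\item $\pi(\cM_0)=Y_0\cup Y_1$, and $\pi$ sends $Q(\lambda_0)$ and $Q(\lambda_1)$ into $Y_0$;
\item $\pi$ commutes with $\mu\mapsto\mu'$ if $\gamma=\gamma'$.
\end{itemize}
Set $\varepsilon_\gamma(\lambda)=\psi_{\pi(Q(\lambda))}$. The degree inequality follows from \eqref{eq:t0} when $Q(\lambda)\in\cM_0$, and from \eqref{eq:t1} and \eqref{eq:loc} otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $B$, $b$, $\kappa$ and the digits $a_k$ be as in Section \ref{sec:sym}. If $p=2$, then $N_{pw}=P_{pw}$. So every character in $\Irr_0(b)$ has degree $f^\kappa$, and $f^\kappa\leq f^\lambda$ for all $\chi^\lambda\in\Irr(B)$. Any bijection will do.

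Let $p$ be odd, and write $\gamma_k$ for the $p^k$-core of $\lambda$. A partition of $p^k$-weight less than $p$ is a $p^{k+1}$-core. Therefore the characters $\chi^\lambda\in\Irr_0(B)$ correspond bijectively to the chains
$$\kappa=\gamma_1\subseteq\gamma_2\subseteq\cdots\qquad\text{with }\gamma_{k+1}\in\cP(\gamma_k,p^k,a_k)\text{ for all }k.$$
Using Proposition \ref{prop:digit} for each $k$ with $a_k\neq0$, define
$$\varepsilon(\chi^\lambda)=\prod_k\varepsilon_{\gamma_k}(\gamma_{k+1})\times\chi^\kappa.$$
The partitions $\gamma_2,\gamma_3,\ldots$ can be recovered in turn from the factors, so $\varepsilon$ is a bijection onto $\Irr_0(b)$. Concatenating tableaux gives
$$\varepsilon(\chi^\lambda)(1)\leq f^\kappa\prod_kf^{\gamma_{k+1}/\gamma_k}\leq f^\lambda.\qedhere$$
\end{proof}

For odd $p$, the bijections just constructed satisfy $\varepsilon(\sgn\cdot\chi)=\sgn\cdot\varepsilon(\chi)$.

\section{A proof of Theorem \ref{thm:A}}

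From now on $p$ is odd.

\begin{prop}\label{prop:alt}
If $n\geq8$ and $p\leq n$, then $\wt A_n$ satisfies {\rm (iG)}.
\end{prop}
\begin{proof}
It suffices to find a bijection $\Irrp(\wt S_n)\to\Irrp(\wt N_n)$ that commutes with multiplication by $\sgn$, preserves central characters and does not increase degrees. Indeed, on both sides a pair $\{\chi,\sgn\cdot\chi\}$ restricts to one invariant character of the even subgroup, while a character fixed by $\sgn$ splits into two conjugates of half its degree. We thus obtain an equivariant bijection for $\wt A_n$ that does not increase degrees. It is good because $|\mathrm{Out}(\wt A_n)|=2$.

Section \ref{sec:B} deals with the characters of $S_n$. Let $B$ be a spin block of maximal defect, with Brauer correspondent $b$. We must match their classes of $p'$-degree, preserving types and without increasing $\delta$. By (S4), a type-preserving matching exists.

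Write $n=pw+r$ with $0\leq r<p$, and $pw=\sum_{k\geq1}a_kp^k$. Note that $pw\geq5$. Since $\wt S_r$ is a normal $p'$-subgroup of $\wt N_n$, all characters in $b$ lie over a single class $\alpha$ of $\wt S_r$. If $\chi\in\Irr(B)$ has $p'$-degree, then its restriction to $\wt N_n$ has a constituent in $b$, so $\chi$ lies over $\alpha$. Restrict $\chi$ to the preimage of $S_{pw}\times S_r$. By (S1), (S2) and Lemma \ref{lem:shifted},
\begin{equation}\label{eq:spinglobal}
\delta(\chi)\geq2^{pw-1}\delta(\alpha).
\end{equation}

A class of $p'$-degree in $b$ has the form $\varphi\circledast\alpha$, where $\varphi$ lies over an $N_{pw}$-orbit $\mathcal O$ of linear characters of $P_{pw}$. The squares of the degrees of all spin characters of $\wt N_{pw}$ over $\mathcal O$ add up to $|\mathcal O|\,|N_{pw}:P_{pw}|$. An orbit of $N_{a_1p}$ on the characters of $P_{a_1p}=C_p^{a_1}$ has length $\binom{a_1}j(p-1)^j\leq(p-1)^{a_1}$, for some $j\leq a_1$. For $k\geq2$, the group $P_{a_kp^k}$ has $p^{ka_k}$ linear characters in all. Therefore
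$$\delta(\varphi)\leq2^{pw}\prod_kx_k,\qquad x_1=\frac{(p-1)^{2a_1}a_1!}{2^{pa_1}},\qquad x_k=\frac{(p(p-1))^{ka_k}a_k!}{2^{p^ka_k}}\quad(k\geq2).$$
By Lemma \ref{lem:num2} we have $\prod_kx_k\leq1/2$, unless $p=5$ and $w\in\{3,4\}$. Outside this exception, \eqref{eq:spinglobal} shows that every type-preserving matching works.

Let $p=5$ and $w\in\{3,4\}$. Then $x_1\leq3/2$ and $\delta(\alpha)\leq r!\leq\frac32\cdot2^r$. So all classes in $b$ have $\delta\leq9\cdot2^{n-2}$. By Lemma \ref{lem:shifted}, it only remains to find a suitable image for $\langle(n)\rangle$, when $B$ is the block containing it. All characters in $B$ and $b$ have $5'$-degree, because $n<25$. The block $B$ contains the classes labelled by
$$(n),\quad(n-5,4,1),\quad(n-5,3,2).$$
If $w=4$, it also contains those labelled by $(n-10,4,3,2,1)$ and by $(n-10,10-i,i)$ for $1\leq i\leq4$. All of these have the type of $\langle(n)\rangle$. So $b$ has at least $3$ classes of this type if $w=3$, and at least $8$ if $w=4$. The sum of $\delta$ over the classes in $b$ is at most $|N_{5w}|\delta(\alpha)=20^ww!\,\delta(\alpha)$. Now
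$$20^3\cdot3!/3=16000<2^{14},\qquad20^4\cdot4!/8=480000<2^{19}.$$
Hence one of these classes has $\delta\leq2^{5w-1}\delta(\alpha)$. By \eqref{eq:spinglobal}, we may take it as the image of $\langle(n)\rangle$.
\end{proof}

\begin{prop}\label{prop:classical}
In the notation of Section \ref{sec:lie}, assume that $G_0$ is the universal covering group of a simple group $X$ of order divisible by $p$. Then $G_0$ satisfies {\rm (iG)}.
\end{prop}
\begin{proof}
By Proposition \ref{prop:cyclic}, we may assume that a Sylow $p$-subgroup $P$ of $G_0$ is not cyclic. The first two cases follow from Lemma \ref{lem:crude}, with the lower bounds for $m(X)$ taken from \cite[Theorem 1.1]{TZ}.

\textbf{Case 1.} Suppose that $G_0$ is one of the groups excluded in Theorem \ref{thm:MCS}. If $p=3$ and $G_0=\SL_3(u)$ with $u\equiv4,7\pmod9$, then $N_X(\bar P)\cong3^2{:}Q_8$. So $i_3(X)=8$, while $m(X)\geq q^2-q\geq20$. If $G_0=\Sp_4(q)$ with $q\geq4$ even, then $N_{G_0}(P)\leq N_0$ has an abelian normal subgroup of index at most $8$, while $m(X)\geq18$.

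\textbf{Case 2.} Suppose that $(q,p)=(2,3)$. Then $\bL\cap\bG_0$ is a torus whose group of fixed points is a $3$-group. Since we may take $N_{G_0}(P)\leq N_0$, we have $i_3(X)=|N_W(R):R|$, where $W=W_G(\bL)$ and $R\in\mathrm{Syl}_3(W)$.

For $\SU_n(2)$ we have $W=S_n$. Writing $n=\sum_k a_k3^k$ in base $3$, we get
$$i_3(X)=\prod_k2^{ka_k}a_k!\leq2^{n/2}\leq(2^n-2)/3\leq m(X).$$
In the other types, $W$ has index at most $2$ in some $C_2\wr S_a$. Writing $a=\sum_k a_k3^k$ in base $3$, we get $i_3(X)\leq\prod_k2^{(k+1)a_k}a_k!\leq2^{a+1}$. For $\SL_n(2)$ we have $n\geq5$, $a=\lfloor n/2\rfloor$ and $m(X)\geq2^{n-1}-1$. For the symplectic and orthogonal groups of dimension $2n$ we have $n\geq4$, $a\leq n$ and $m(X)\geq2^{n+1}$. (The assumption on $G_0$ excludes $\Sp_6(2)$ and $\Omega_8^+(2)$.) In each case $i_3(X)\leq m(X)$.

\textbf{Case 3.} In all other cases, let $\Omega$, $\chi_0$, $\chi$ and $\varphi$ be as in Theorem \ref{thm:MCS}, and put $\varphi_0=\Omega(\chi_0)$. By part (b) of that theorem,
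$$\varphi(1)=\frac{|W_G(\bL)|}{|W_H(\bH_0)_\lambda|}\,\eta(1)\,|L^*:H_0|_{q'}\,\lambda(1).$$
By \eqref{eq:BMM} and Lemma \ref{lem:formula}, this equals $|\sR_\bL^\bG\chi(1)|$. So Theorem \ref{thm:lusztig} gives $\varphi(1)\leq\chi(1)$.

Restriction from $G$ to $G_0$ is multiplicity free \cite{Lus}, so $\chi(1)=|G:G_{\chi_0}|\,\chi_0(1)$. Clifford's theorem gives $\varphi(1)\geq|N:N_{\varphi_0}|\,\varphi_0(1)$. We have $G=G_0N$ and $N=N_0N_N(P)$, and $\Omega$ is equivariant. Hence the two indices are equal, and $\varphi_0(1)\leq\chi_0(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $S$ be quasisimple with cyclic centre, and let $p$ divide the order of $X=S/Z(S)$. By Theorem \ref{thm:HMN} and Proposition \ref{prop:cyclic}, it suffices to prove (iG) under the following assumptions: $p$ is odd, the Sylow $p$-subgroups of $S$ are not cyclic, and $X$ is neither of exceptional Lie type nor of Lie type in characteristic $p$. This rules out $A_5$, $L_3(2)$, $U_4(2)\cong\mathrm{PSp}_4(3)$ and $J_1$.

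Proposition \ref{prop:alt} covers $A_n$ for $n\geq8$, including $A_8\cong L_4(2)$. Proposition \ref{prop:classical} covers the classical groups without exceptional Schur multiplier. By the classification, every remaining $X$ appears in Table \ref{tab}. These groups are treated in Proposition \ref{prop:small} below.
\end{proof}

\section{The sporadic and small cases}

Table \ref{tab} uses the notation of \cite{Atlas}. It lists $m(X)$, and also $i_p(X)$ for each odd prime $p$ for which the Sylow $p$-subgroups of $X$ are not cyclic. Three values are omitted: $i_{11}(J_4)=240$, $i_{11}(M)=600$ and $i_{13}(M)=288$. Character degrees and local subgroups are taken from \cite{Atlas}; for the Sylow normalisers of the sporadic groups see also \cite{Wil}. Entries larger than $m(X)$ are starred.

\begin{table}[ht]
\small
$$\begin{array}{l|r|lll||l|r|lll}
X&m(X)&i_3&i_5&i_7&X&m(X)&i_3&i_5&i_7\\\hline
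A_6&3&4^*&&&HS&22&32^*&16&\\
A_7&4&4&&&McL&22&8&24^*&\\
L_3(4)&6&8^*&&&Suz&12&16^*&24^*&\\
U_4(3)&6&4&&&Co_3&23&32^*&48^*&\\
U_6(2)&21&8&&&Co_2&23&32^*&96^*&\\
S_6(2)&7&4&&&Co_1&24&8&16&72^*\\
O_7(3)&27&4&&&He&51&8&48&18\\
O_8^+(2)&8&4&16^*&&Ru&28&16&32^*&\\
{}^2F_4(2)'&26&8&48^*&&O'N&342&320&&24\\
M_{11}&10&16^*&&&Fi_{22}&78&4&96^*&\\
M_{12}&10&4&&&Fi_{23}&782&8&192&\\
M_{22}&10&8&&&Fi_{24}'&783&8&1152^*&36\\
M_{23}&22&16&&&HN&133&8&8&\\
M_{24}&23&8&&&Ly&2480&32&16&\\
J_2&6&8^*&12^*&&Th&248&4&96&144\\
J_3&18&8&&&B&4371&8&16&576\\
J_4&1333&32&&&M&196883&64&96&36
\end{array}$$
\caption{Minimal degrees and the indices $|N_X(\bar P):\bar P|$.}\label{tab}
\end{table}

\begin{prop}\label{prop:small}
Let $S$ be quasisimple with cyclic centre, and suppose that $X=S/Z(S)$ appears in Table \ref{tab}. Then $S$ satisfies {\rm (iG)} for every odd prime $p$ dividing $|X|$.
\end{prop}
\begin{proof}
By Proposition \ref{prop:cyclic} and Lemma \ref{lem:crude}, only the starred entries remain. Put $i=i_p(X)$ and $N=N_S(P)$, and let $\psi\in\Irrp(N)$. Recall that $\psi(1)$ divides $i$. In the first three cases we check the hypothesis of Lemma \ref{lem:crude}(a).

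\textbf{Case 1.} Let $p=3$, and let $X$ be $A_6$, $L_3(4)$, $J_2$ or $Suz$. Then $m(X)$ is divisible by $3$. The next smallest degrees are $4$, $8$, $14$ and $66$ respectively, and each is at least $i$.

\textbf{Case 2.} Let $p=3$ and $X\in\{M_{11},HS\}$, or let $p=5$ and $X\in\{{}^2F_4(2)',Ru,Fi_{22},Fi_{24}'\}$. Then $|\bar P:\bar P'|=p^2<i$. Lemma \ref{lem:crude}(b) gives $\psi(1)<i$, so $\psi(1)\leq i/2\leq m(X)$.

\textbf{Case 3.} Let $p=5$ and $X\in\{J_2,Suz\}$. Then $P\cong5^2$ and $m(X)=i/2$. If $\psi(1)=i$, then $N_X(\bar P)/\bar P$ has a regular orbit on $\Irr(P)$. For $J_2$ this group is dihedral of order $12$ and acts faithfully. Its six reflections fix the six lines of $\Irr(P)$, so there is no regular orbit. For $Suz$, a regular orbit would contain all $24$ nontrivial characters of $P$. Then $N$ would be transitive on $P\setminus\{1\}$, whereas $Suz$ has two classes of elements of order $5$. Hence $\psi(1)\leq m(X)$.

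\textbf{Case 4.} There remain $Co_2$ and $Co_3$ with $p\in\{3,5\}$, $Co_1$ with $p=7$, and $McL$ and $O_8^+(2)$ with $p=5$. Here $S$ has at most one nontrivial irreducible character $\chi$ of degree less than $i$. We may assume that $\chi$ exists. It has degree $m(X)$, and it is $A$-invariant by uniqueness. Let $\nu$ be its central character.

Take a good bijection $\Omega$ with $\Omega(1_S)=1_N$. Since $|\mathrm{Out}(S)|\leq2$, it stays good if we interchange the images of two $A$-invariant characters over $\nu$. So it suffices to find a nontrivial $A$-invariant $\psi\in\Irrp(N)$ over $\nu$ with $\psi(1)\leq m(X)$.

For the Conway groups $\mathrm{Out}(S)=1$. Any nontrivial irreducible character of $N/P$ over $\nu$ will do, as its degree is at most $\sqrt i<m(X)$.

For $McL$ and $O_8^+(2)$ we have $|\bar P:\bar P'|=25<2i$. By Lemma \ref{lem:crude}(b), at most one character in $\Irrp(N)$ over $\nu$ has degree $i$. The others have degree at most $i/2\leq m(X)$. The group $S$ has a second nontrivial $A$-invariant character $\chi_1$ of $5'$-degree over $\nu$, namely the unique one of degree $231$ or $56$ respectively. One of $\Omega(\chi)$ and $\Omega(\chi_1)$ is the required $\psi$.
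\end{proof}

\section{Appendix}

We prove here the two numerical estimates used above.

\begin{lem}\label{lem:num1}
Let $2\leq a<m$ be integers. Then $g(am,m)\geq(a-1)(m-1)^a$. If $a\geq5$, then $g(am,2m)\geq a!\,(m-1)^a$.
\end{lem}
\begin{proof}
For $a=2$, the number $g(2m,m)$ is the $m$th Catalan number. It equals $5$ for $m=3$, and it is multiplied by $(4m+2)/(m+2)>9/4$ when $m$ increases by one. Hence it exceeds $(m-1)^2$.

For $a\geq3$, write
$$\binom{am}m=a\prod_{i=1}^{m-1}\frac{(a-1)m+i}i.$$
The first factor of the product is at least $a^2$, the second is at least $m+1$, and the others are at least $a$. Thus $g(am,m)\geq a^m\geq a(m-1)^a$, where the last step uses $3\leq a\leq m-1$. Finally, for $a\geq5$ we have
$$\frac{g(am,2m)}{g(am,m)}=\frac{m+1}{2m+1}\prod_{i=1}^m\frac{(a-2)m+i}{m+i}\geq\frac12\Big(\frac{a-1}2\Big)^{a+1}\geq(a-1)!.$$
The last inequality reads $32\geq24$ for $a=5$. It follows in general by induction, since $(1+\frac1{a-1})^{a+1}>2$.
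\end{proof}

\begin{lem}\label{lem:num2}
Let $w\geq1$, and let $x_k$ be as in the proof of Proposition \ref{prop:alt}. Then $\prod_kx_k\leq1/2$, unless $p=5$ and $w\in\{3,4\}$. In these two cases the product is $3/4$ and $3/2$ respectively.
\end{lem}
\begin{proof}
We have $x_k=1$ if $a_k=0$. Suppose that $k\geq2$ and $a_k\geq1$, and put $m=p^k\geq9$. Then
$$x_k\leq(p^{2k+1}/2^m)^{a_k}\leq(m^{5/2}/2^m)^{a_k}.$$
This is less than $1/2$, and it is less than $1/4$ if $p\geq5$.

Suppose that $a=a_1\geq1$. If $p\geq11$, then $a!\leq(p/2)^a$ gives $x_1\leq(p(p-1)^2/2^{p+1})^a<1/2$. If $p=7$, then $x_1=(9/32)^aa!$, which is less than $1/2$ for $1\leq a\leq6$. If $p\in\{3,5\}$, then $x_1=a!/2^a$, which takes the values $1/2$, $1/2$, $3/4$, $3/2$ for $a=1,2,3,4$. The lemma follows.
\end{proof}

\end{document}
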